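# High-accuracy log-concave sampling with subpolynomial dimension dependence via lazy score simulation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Altschuler and Chewi showed that a strongly log-concave, log-smooth distribution on $\mathbb R^d$ with condition number $\kappa$ can be sampled to accuracy $\varepsilon$ with $\kappa d^{1/2}\operatorname{polylog}(\kappa d/\varepsilon)$ first-order queries. The dimension exponent of high-accuracy samplers has since fallen to $1/5$. Arbitrarily small exponents are also known, but at the price of a power of $1/\varepsilon$ and at least linear dependence on $\kappa$.

We prove that for every $\delta>0$,
$$\kappa^{2/3}\,d^{\delta}\operatorname{polylog}(\kappa d/\varepsilon)$$
gradient queries suffice, without a warm start, in total variation, KL divergence and Wasserstein distance. For constant $\kappa$ and $\varepsilon$ the cost is $\exp(O(\sqrt{\log d}\,\log\log d))$, against a known lower bound of $\exp(\Omega(\log^{1/3}d))$. The proof has two parts. A subcritical branching recursion simulates smoothed scores with Gaussian noise to high accuracy. A three-point inequality for shifted divergences then gives accelerated mixing from a cold start.

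## 1 Introduction

Let $\pi\propto e^{-f}$ be a density on $\mathbb R^d$ with $\alpha I\preceq\nabla^2f\preceq\beta I$, and let $\kappa=\beta/\alpha$. We study the number of gradient evaluations needed to sample from $\pi$. A sampler has *high accuracy* if this number is polylogarithmic in the inverse error. Altschuler and Chewi [AC24], and independently Fan, Yuan and Chen [FYC23], gave high-accuracy samplers of cost $\widetilde O(\kappa d^{1/2})$. Later work has left two gaps.

**The gap between subpolynomial and high-accuracy samplers.** The best dimension dependence known at high accuracy is $d^{1/5}$ [CCLZ26c]. At constant accuracy and $\kappa=2$, however, $O_\delta(d^\delta)$ queries suffice for every $\delta>0$ [Ope26]. The extension of this result to general parameters costs $O_\delta(\kappa(d+\kappa+1/\varepsilon)^\delta)$ [GYH+26], which is not a high-accuracy bound.

**The cost of a cold start.** Sublinear dependence on $\kappa$ is known only with polynomial dependence on $d$. Examples are $\kappa^{2/3}d^{1/3}$ [CCRZ26] and, given a warm start, $\kappa^{1/2}d^{1/4}$ [CCLZ26a, YGC26]. This raises the following question.

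> *Can one sampler be subpolynomial in $d$, sublinear in $\kappa$ and polylogarithmic in $1/\varepsilon$, with no warm start?*

### 1.1 Contributions

**Result 1: Faster high-accuracy log-concave sampling.** We answer the question affirmatively.

**Theorem 1.1.** *Let $f\in C^2(\mathbb R^d)$ satisfy $0\prec\alpha I\preceq\nabla^2f\preceq\beta I$, and let $\varepsilon\in(0,1)$. Put $L=2+\log(\kappa d/\varepsilon)$ and $X=2+\log d/\log L$. There is an algorithm that, given the minimizer of $f$, makes at most*
$$\kappa^{2/3}\,L^{O(\sqrt{X\log X})}$$
*gradient queries on every run. Its output law $\mu$ satisfies $\mathsf d(\mu,\pi)\le\varepsilon$ for each $\mathsf d\in\{\mathsf{TV},\sqrt{\mathsf{KL}},\sqrt\alpha\,W_2\}$.*

Since $C\sqrt{X\log X}\le\delta X+O(\delta^{-1}\log\delta^{-1})$, the cost is at most
$$\kappa^{2/3}\,d^\delta\,L^{O(\delta^{-1}\log\delta^{-1})}\qquad\text{for all }\delta\in(0,\tfrac12).$$
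If $\kappa$ and $1/\varepsilon$ are polynomially bounded in $d$, it is $\kappa^{2/3}\exp(O(\sqrt{\log d}\log\log d))$. Together with the lower bound of Zhou and Suzuki [ZS26], this shows that the query complexity at $\kappa=2$ and $\varepsilon=1/10$ is $\exp((\log d)^{\Theta(1)})$, with exponent between $1/3-o(1)$ and $1/2+o(1)$.

| Reference | Complexity | High accuracy? | Cold start? |
|---|---|---|---|
| [AC24, FYC23] | $\kappa d^{1/2}$ | Yes | Yes |
| [CCRZ26] | $\kappa^{2/3}d^{1/3}$ | Yes | Yes |
| [CCLZ26a, YGC26] | $\kappa^{1/2}d^{1/4}$ | Yes | No |
| [CCLZ26b] | $\kappa^{7/6}d^{1/6}+\kappa^{1/2}d^{1/4}$ | Yes | Yes |
| [YGC26] | $\kappa^{6/7}d^{1/4}$ | Yes | Yes |
| [CCLZ26c] | $\kappa d^{1/5}$ | Yes | Yes |
| [Ope26, GYH+26] | $\kappa(d+\kappa+1/\varepsilon)^\delta$ | No | Yes |
| **Theorem 1.1** | $\kappa^{2/3}d^\delta$ | **Yes** | **Yes** |

*Table 1. Query bounds up to logarithmic factors. Here $\delta>0$ is arbitrary.*

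The theorem has two limitations. It does not cover the $\chi^2$ divergence, which [AC24] does. Also, bounds of the form $\sqrt\kappa\operatorname{poly}(d)$ remain smaller when $\kappa$ is a sufficiently large power of $d$; see [ZS26, Table 1].

**Result 2: Smoothed scores with Gaussian noise.** The main tool is Theorem 4.1. It returns the score of $\pi*\mathcal N(0,tI)$ plus isotropic Gaussian noise, to high accuracy in total variation and at subpolynomial cost. The evaluation point may itself be unknown and specified through other scores.

**Result 3: Sampling beyond log-concavity.** Through the proximal sampler we obtain the high-accuracy rate $\kappa d^\delta$ under a log-Sobolev inequality (Corollary 5.6).

### 1.2 Challenges and techniques

**From high order to high accuracy.** Following [Ope26], we express a noisy score through other scores whose errors matter less. Unrolling this recursion to error $\varepsilon$ costs more than any power of $\log(1/\varepsilon)$. We unroll it only until the leaves have inverse-polynomial influence. A Gaussian centered at the resulting estimate is then so close to the correct one that it needs correcting only rarely. The correction calls the same routine at the leaves, and these calls form a subcritical branching process.

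For the recursion to close, its noise requirements must not tighten with depth. We arrange this by keeping evaluation points symbolic and drawing a fresh noisy copy whenever one is needed.

**Acceleration away from equilibrium.** High-order integrators for smoothed potentials are accurate at equilibrium, but need not be accurate from a cold start. We add one random quadrature node, which makes the entropy error second order. We then compare the law at time $k$ with the laws at times $k\pm1$ through a shifted KL divergence. The momentum cancels to first order in this comparison, which yields an accelerated rate.

### 1.3 Related work

**Subpolynomial sampling.** The closest work is [Ope26]. We owe to it the use of a measure-preserving flow to make the error of a conditional mean Gaussian, the control of cumulants over all splittings of their indices, the absorption of noise into Gaussian seeds, and the removal of smoothing by variance halving. We prove the versions we need, with explicit dependence on the order. Picard collocation for sampling appears in [LSV18], and is combined with smoothing in [CCLZ26b]. Our lazy correction is in the spirit of Bernoulli factories and first-order rejection sampling [CCDR26].

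**Acceleration.** Our outer chain is a reflected proximal sampler in the sense of [CCLZ26a, YGC26], whose accelerated rates assume a warm start. The random node follows [SL19]. Accelerated entropy decay in continuous time was proved in [Lu26]; see also [MW26]. Our discrete argument uses shifted divergences [FMTT18, AC23, AC24], and echoes the relation between waves and random walks in [Car85].

### 1.4 Organization

Section 2 fixes notation. Section 3 proves a Gaussian identity for scores, §4 turns it into an algorithm, and §5 builds the sampler. Section 6 lists open questions. The appendices contain the deferred proofs.

## 2 Preliminaries

### 2.1 Notation

Rescale and translate so that $\beta=1$ and the minimizer is $0$. Write $\gamma_v=\mathcal N(0,vI)$ and $\gamma=\gamma_1$. For tensors, $|\cdot|$ is the Hilbert–Schmidt norm. The letters $c,C$ denote universal constants. We count only queries.

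Adding constants to $L$ and $X$ does not affect Theorem 1.1. So assume $L\ge L_0$ and $d,\kappa,1/\varepsilon\le e^L$, and set
$$n=\lceil L^2\rceil,\quad K=n^{C_0},\quad X=X_0+\frac{\log d}{\log L},\quad J=\lceil\sqrt{X\log X}\rceil,\quad \omega=K^{-J},\quad\Lambda=\frac{2K^3}{\omega}.$$
Here $C_0,X_0,L_0$ are large universal integers, chosen in that order. Note that $K^X$ and $\Lambda$ are $e^{O(L)}$.

A quantity is *negligible* if it is at most $e^{-cL^2}$. It remains negligible when multiplied by $e^{O(L)}$.

### 2.2 Divergences and smoothed scores

If $\nu$ is $(1/a)$-strongly log-concave, it satisfies the Poincaré and log-Sobolev inequalities with constant $a$, and Talagrand's inequality $W_2^2(\mu,\nu)\le2a\,\mathsf{KL}(\mu\|\nu)$ [BGL14]. Moreover $\nu*\gamma_v$ is $1/(a+v)$-strongly log-concave, and by [CCSW22, Appendix A.4],
$$\mathsf{KL}(\mu*\gamma_v\,\|\,\nu*\gamma_v)\le\frac a{a+v}\,\mathsf{KL}(\mu\|\nu).\tag{2.1}$$
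If $G\sim\gamma$ is independent of $(A,B)$, the chain rule and convexity give
$$\mathsf{KL}(\operatorname{law}(A,G+B)\,\|\,\nu\otimes\gamma)\le\mathsf{KL}(\operatorname{law}A\,\|\,\nu)+\tfrac12\mathbb E|B|^2.\tag{2.2}$$

Let $e^{-f_t}=e^{-f}*\gamma_t$, $\pi_t=\pi*\gamma_t$ and $g_t=\nabla f_t$. We call $g_t$ the *score at scale $t$*. For $t>0$, the function $f_t$ is smooth and $0\preceq\nabla^2f_t\preceq I$. If $Y$ has density proportional to $e^{-f-|\cdot-y|^2/2t}$, then
$$g_t(y)=\mathbb E\nabla f(Y)=(y-\mathbb EY)/t.\tag{2.3}$$

**Lemma 2.1 (Crude scores).** *For $t\le1/2$, $O(\log(2+|y|))$ queries yield a vector $v$ with $|v-g_t(y)|\le3\sqrt{td}$ and $|v|\le2|y|$.*

*Proof.* Iterate the $t$-contraction $v\mapsto\nabla f(y-tv)$ from $0$. The iterates have norm at most $2|y|$. After the stated number of steps they are within $\sqrt t$ of the fixed point. By (2.3), the contraction moves $g_t(y)$ by at most $\mathbb E|Y-\mathbb EY|\le\sqrt{td}$. So $g_t(y)$ is within $2\sqrt{td}$ of the fixed point. ∎

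## 3 A Gaussian identity for scores

This section writes a noisy score as one score at a finer scale plus a small combination of other scores.

**Theorem 3.1.** *Let $t\le1/\Lambda$, $\theta\in(0,1]$ and $\lambda=\theta\omega/K^2$. There are $m\le K$ and scalars $t_i,a_i,a_i',A_{ij},b_i$, independent of $f$, with the following properties.*

1. *$t/9\le t_i\le t$ and $t_m=t/4$.*
2. *$a_i\in[0,1]$, $|a_i'|\le1$ and $1-a_i\le(1-1/K)\sqrt{t_i/t}$.*
3. *$\sum_j|A_{ij}|\le\omega/(3K)$ and $\sum_i|b_i|\le\theta$.*
4. *For any $y$, draw $\tilde y\sim\mathcal N(y,tI)$ and $z\sim\gamma$ independently. Set $v_0=g_t(y)$ and*
$$v_i=g_{t_i}\Big((1-a_i)y+a_i\tilde y+a_i'\sqrt t\,z+\sum_{0\le j<i}A_{ij}v_j\Big),\qquad1\le i\le m.\tag{3.1}$$
*Then the $W_2$ distance from the law of $v_m+\sum_{i=0}^mb_iv_i-\sqrt t\,z/\lambda$ to $\mathcal N(g_t(y),t\lambda^{-2}I)$ is $\sqrt t$ times a negligible quantity.*

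### 3.1 Three flows

Fix $y$ and $t$. Define
$$F(x)=t^{-1}\big[f(y-tv_0+\sqrt t\,x)-\sqrt t\langle v_0,x\rangle\big],\qquad e^{-tF_r}=e^{-tF}*\gamma_r.$$
Then $\partial_rF_r=\frac12\Delta F_r-\frac t2|\nabla F_r|^2$. For $|\rho|\le0.9$, let
$$T_j(\rho,u)=\nabla^jF_{1-\rho^2}(\rho u),\qquad M=T_1,\qquad H=T_2.$$
Completing the square gives
$$\sqrt t\,M_\rho(u)=g_{t(1-\rho^2)}\big(y+\sqrt t\rho u-\rho^2tv_0\big)-v_0.\tag{3.2}$$
In particular $M_0=0$ and $0\preceq H\preceq I$.

Let $p_\rho\propto e^{-U_\rho}$, where $U_\rho(u)=|u|^2/2+tF_{1-\rho^2}(\rho u)$. The normalizing constant does not depend on $\rho$. We have $p_0=\gamma$, $\nabla U=u+t\rho M$ and $I\preceq\nabla^2U\preceq2I$.

Let $\delta v=\langle\nabla U,v\rangle-\operatorname{div}v$ be the adjoint of the gradient, applied to one index of a tensor. Consider three vector fields in the variables $(\rho,u,z)$:
$$\mathsf D=\partial_\rho-tM\cdot\nabla_u,\qquad\mathsf A=z\cdot\nabla_u-\nabla U\cdot\nabla_z,\qquad\mathsf B=Hz\cdot\nabla_u-\delta H\cdot\nabla_z.$$

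The equation for $F_r$ gives $\partial_\rho U=t\,\delta M$, that is, $\partial_\rho p_\rho=\operatorname{div}(tMp_\rho)$. So the flow of $\mathsf D$ transports the family $p_\rho\otimes\gamma$. Writing $\delta_z$ for the Gaussian adjoint in $z$, we also have
$$\mathsf B\phi=\delta_z(H\nabla_u\phi)-\delta_u(H\nabla_z\phi),\tag{3.3}$$
and the same formula holds for $\mathsf A$ with $I$ in place of $H$. Hence $\mathsf A$ and $\mathsf B$ preserve $p_\rho\otimes\gamma$.

Below, $\mathsf V=c_1\mathsf D+c_2\mathsf A+c_3\mathsf B$ with constants $|c_i|\le1$. Its coefficients are smooth and grow at most linearly, by (A.1). Its flow therefore exists while $|\rho|\le0.9$. Started from $p_\rho\otimes\gamma$, it has law $p_\rho\otimes\gamma$ at each later time, for the current value of $\rho$.

Direct differentiation, with (A.2) for the first identity, gives
$$\mathsf DM=\delta H,\qquad\mathsf AM=\rho Hz,\qquad\mathsf BM=\rho H^2z.\tag{3.4}$$
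Run $\mathsf D+\lambda\mathsf B$ from $\rho=0$ and $(u,z)\sim\gamma\otimes\gamma$ until $\rho_*=\sqrt3/2$, ending at $(u_*,z_*)$. Along this flow, $M+z/\lambda$ has derivative $\lambda\mathsf BM$. Therefore
$$M_{\rho_*}(u_*)-\frac z\lambda-\lambda\int_0^{\rho_*}\mathsf BM\,d\rho=-\frac{z_*}\lambda\sim\mathcal N(0,\lambda^{-2}I).\tag{3.5}$$
The next lemma, proved in Appendix A.1, allows us to discretize this identity.

**Lemma 3.2 (Regularity).** *For $\phi\in\{M,z,\nabla U,Hz,\delta H,\mathsf BM\}$ and $k\ge0$,*
$$\|\mathsf V^k\phi\|_{L^2(p_\rho\otimes\gamma)}\le\sqrt d\,(k+2)^{C(k+1)}.$$

Divide a time interval of length $T\le2$ into $n^{C_1}$ equal pieces, with $n$ Chebyshev nodes (of the first kind) in each. On a piece of length $\ell$, interpolation approximates a function and its derivative with errors at most $\ell^n$ and $\ell^{n-1}$ times the supremum of its $n$th derivative. This applies to $L^2$-valued functions by duality.

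Thus, for a large universal $C_1$, each $\phi$ above and its derivative along the flow are approximated with negligible $L^2$ error. The absolute interpolation weights sum to at most $n$. By Markov's polynomial inequality, the differentiation weights sum to at most $2n^3/\ell$.

### 3.2 Proof of Theorem 3.1

Put $\varpi=\omega/K$. A *program* has inputs $(u,z)$ and computes, in order, quantities
$$o_i=\varpi M_{\rho_i}(u+\ell_i).$$
Here $\ell_i$ is a *form*, meaning a scalar linear combination of $u,z,o_1,\dots,o_{i-1}$. The outputs are also forms. The *mass* of a form is the sum of its absolute coefficients, and the *spread* of a program is the largest mass of an $\ell_i$. A program *computes* a function at $\rho$ if its error in $L^2(p_\rho\otimes\gamma)$ is negligible.

**Lemma 3.3 (Computing flows).** *Run $\mathsf V$ for time $T\le2$. Suppose that at each node its $u$- and $z$-components are computed by programs of size $n^{O(1)}$, spread at most $\sigma\le0.1$ and output mass at most $\mathfrak m$, where $2n\mathfrak mT\le0.01$. Then a program of size $n^{O(1)}$ and spread at most $1.01\sigma+0.01$ computes the states at all nodes and at the endpoint. Each computed state is $(u,z)$ plus forms of mass at most $2n\mathfrak mT$.*

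The proof is by Picard iteration and is in Appendix A.2. We may then evaluate $\varpi M$ at the computed nodes and differentiate the interpolant. For $T\ge n^{-O(1)}$, this computes $\varpi\mathsf VM$ at the initial point, as a form of mass $n^{O(1)}$ involving only the $o_i$.

We use this construction three times. The exponents in $n^{O(1)}$ do not depend on $C_0$.

*First*, the components of $\mathsf D$ and $\mathsf A$ are exact programs of spread $0$ and mass at most $2$, because $t\le\varpi$. Take $T=1/(400n)$. By (3.4) we compute $\varpi\,\delta H$ and $\varpi\rho Hz$. So for $n^{-O(1)}\le\rho\le\rho_*$, we compute the components of $\varpi\mathsf B$ with mass $n^{O(1)}$.

*Second*, apply the construction to $\mathsf V=\varpi\mathsf B$ with a small enough $T=n^{-O(1)}$. This computes $\varpi^2\mathsf BM$ with mass $n^{O(1)}$.

*Third*, apply Lemma 3.3 to $\mathsf D+\lambda\mathsf B$ on $[0,\rho_*]$. All nodes satisfy $\rho\ge n^{-O(1)}$. The field has mass at most $t/\varpi+n^{O(1)}\lambda/\varpi\le n^{O(1)}/K$, which is small enough when $C_0$ is large. Run the second program at each computed node, integrate the interpolant, and finally evaluate $M_{\rho_*}$ at the computed endpoint.

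Programs of spread at most $1/2$ are Lipschitz with constant twice their output mass (Appendix A.2). So the result computes the left side of (3.5). It has size at most $K$ and spread at most $0.1$, and all $\rho_i$ lie in $[12/K,0.9]$. The integral term combines values of $M$ with total weight at most $n^{O(1)}\lambda/\varpi\le\theta/2$.

Now substitute $u=(\tilde y-y)/\sqrt t$ and use (3.2). This gives (3.1) with
$$t_i=t(1-\rho_i^2),\qquad a_i\in[0.9\rho_i,1.1\rho_i],\qquad\sum_j|A_{ij}|\le0.2\varpi+t\le\varpi/3.$$
Multiplying (3.5) by $\sqrt t$ and adding $v_0$ gives property 4. Property 2 follows from $(1-0.9\rho)^2\le(1-\rho^2)(1-\rho/6)$ for $\rho\in[0,0.9]$. ∎

## 4 High-accuracy simulation of noisy scores

A *circuit* is a finite list of *gates*
$$v_i=g_{t_i}\Big(c_i+\sum_{j<i}A_{ij}v_j\Big).$$
The scalars $t_i,A_{ij}$ and the *offsets* $c_i\in\mathbb R^d$ are known. The values $v_i$ are not. The circuit is *admissible* if for every $i$,
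$$t_i\le1/\Lambda\qquad\text{and}\qquad\sum_j|A_{ij}|\max\{1,\sqrt{t_j/t_i}\}\le\omega.\tag{4.1}$$

**Theorem 4.1.** *Let $v$ be a gate of scale $t$ in an admissible circuit with at most $K$ gates and offsets of norm $e^{O(L^2)}$. One can sample from $\mathcal N(v,\Lambda^2tI)$ with negligible total variation error, using $K^{O(J)}$ gradient queries on every run.*

### 4.1 One step of the recursion

A *request* is a pair $(v,\theta)$, where $v$ is a gate of some scale $t$ in an admissible circuit and $0<\theta\le1/K$. An *exact answer* is a fresh draw from $\mathcal N(v,\Lambda_\theta^2tI)$, where $\Lambda_\theta=2K^2/(\theta\omega)$. Thus $\Lambda_\theta=2/\lambda$ and $\Lambda_{1/K}=\Lambda$. To *pad* a Gaussian error means to add independent Gaussian noise so that it reaches a prescribed variance.

Write $v=g_t(y)$ with $y=c+\sum_jA_jv_j'$, where $v_j'$ has scale $t_j'$. We answer $(v,\theta)$ as follows.

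1. For each $j$, average the answers to $4K^6$ *inner* requests $(v_j',1/K)$. Substitute the averages into the formula for $y$ and pad the error to variance $t$. Call the result $\tilde y$.
2. Draw $z\sim\gamma$. Append the gates (3.1) to the circuit, with $v_0=v$ and with $y$ replaced by its formula.
3. Make one *fine* request $(v_m,\theta)$, and *outer* requests $(v_i,2\theta^2)$ for $0\le i\le m$. Substitute the answers into $v_m+\sum_ib_iv_i-\sqrt t\,z/\lambda$ and pad their error to variance $\Lambda_\theta^2t/2$. Call the result $a$.
4. Return $a+\frac12\Lambda_\theta\sqrt t\,G$, where $G\sim\gamma$.

**Lemma 4.2.** *The enlarged circuit is admissible. If the subsidiary answers are exact, the returned answer is exact up to negligible total variation error.*

*Proof.* For a new gate, Theorem 3.1 bounds the sum in (4.1) by
$$(1-a_i)\sqrt{t/t_i}\;\omega+3\cdot\frac{\omega}{3K}\le\omega.$$
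Both paddings are possible. In step 1 the variance is at most $\omega^2\Lambda^2t/(4K^6)=t$. In step 3 it is at most $\Lambda_\theta^2t/4+\theta^2\Lambda_{2\theta^2}^2t=\Lambda_\theta^2t/2$.

Hence $\tilde y\sim\mathcal N(y,tI)$. The returned vector is the variable in Theorem 3.1(4) plus independent Gaussian noise of variance $3\Lambda_\theta^2t/4$. This noise converts the $W_2$ bound into a total variation bound. ∎

### 4.2 A finite tree

Start from $(v,1/K)$ with weight $1$ and expand requests recursively. A request with parameter $\theta$ and weight $w$ gives its children the weights
$$\tfrac34w\ \text{(fine)},\qquad6\theta w\ \text{(outer)},\qquad24\omega w\ \text{(inner)}.$$
Requests of weight at most $\zeta=K^{-2X}$ are *leaves*. Each request carries its own copy of the circuit. The shape of the tree does not depend on the offsets.

**Lemma 4.3 (Size).** *The tree has height at most $n$. If its circuits have at most $K^2$ gates, it has at most $B=K^{O(J)}$ nodes. The implied constant does not depend on $X_0$.*

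*Proof.* Each edge multiplies the weight by at most $3/4$, so the height is $O(\log(1/\zeta))=O(L)$, which is at most $n$.

Since $24\omega\le K^{1-J}$, a path contains $O(X/J)$ inner edges. After $i$ outer edges since the last inner edge, $\theta=\frac12(2/K)^{2^i}$. The next outer edge multiplies the weight by at most $K^{-2^{i-1}}$. Hence each stretch without inner edges contains $O(\log X)$ outer edges.

A path therefore has $O(X\log X/J)=O(J)$ edges that are not fine. It is determined by its length and by the positions and labels of those edges. Each node has at most $K^9$ children, which gives the bound. ∎

We compare two executions of the tree that use the same Gaussian draws.

- In the *accurate execution*, a leaf $(v,\theta)$ obtains an exact answer to $(v,1/K)$ from an oracle. It then pads to variance $\Lambda_\theta^2t$.
- In the *cheap execution*, a leaf evaluates its circuit gate by gate using Lemma 2.1. It then adds the same padding vector.

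Let $a$ and $\hat a$ be the respective results of step 3 at the root.

**Lemma 4.4 (Stability).** *Except with negligible probability, $|a-\hat a|\le7\Lambda(\sqrt d+L)\,\zeta\sqrt t$.*

*Proof.* Except with negligible probability, every oracle answer at scale $t$ is within $\Lambda\sqrt t(\sqrt d+L)$ of its mean. Assume this. By (4.1) and induction over gates, crude evaluation of a gate at scale $t$ has error at most $6\sqrt{td}$.

For a node of scale $t$ and weight $w$, put $\Theta=7\Lambda(\sqrt d+L)\sqrt t\,\zeta/w$. Suppose the node has height at most $i$, and that all offsets of its circuit differ by at most $e$ between the two executions. We claim that its answers differ by at most
$$\ell_ie+\Theta,\qquad\text{where }\ell_i=2(1+5/K)^i\le3.$$

At a leaf, the true gate values differ by at most $e/(1-\omega)\le2e$. Since $w\le\zeta$, the claim holds.

At an internal node, the inductive hypothesis and (4.1) show that the two values of $\tilde y$ differ by at most
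$$e'=(1+3\omega)e+\Theta/24.$$
The new offsets are $(1-a_j)c+a_j\tilde y+a_j'\sqrt t\,z$, so they also differ by at most $e'$. The fine child has scale $t/4$ and weight $3w/4$. The outer children have total coefficient at most $\theta$. Thus the answers differ by at most
$$(1+\theta)\ell_{i-1}e'+\tfrac23\Theta+\tfrac16\Theta\le\ell_ie+\Theta.$$
At the root, take $e=0$ and $w=1$. ∎

### 4.3 Proof of Theorem 4.1

**The lazy routine.** Let $p=1/(8B)$. Perform the cheap execution and return $\hat a+\frac12\Lambda\sqrt t\,Z$, where $Z$ is generated as follows.

- With probability $1-p$, draw $Z\sim\gamma$.
- With probability $p$, perform the accurate execution and put $\Delta=2(a-\hat a)/(\Lambda\sqrt t)$. Replace $\Delta$ by $0$ if $|\Delta|>p/(2L)$. Draw $Z$ from the density proportional to $(R_\Delta-1+p)_+\,\gamma$, where $R_\Delta(x)=e^{\langle\Delta,x\rangle-|\Delta|^2/2}$.

**Correctness with an oracle.** For the analysis, perform both executions whatever the coin shows. Since $\sqrt d\le K^{X/2}$ and $B=K^{O(\sqrt{X\log X})}$, a large $X_0$ ensures $14(\sqrt d+L)\zeta\le p/(2L)$. By Lemma 4.4, $\Delta$ is replaced only with negligible probability.

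Condition on both executions. The mixture defining $Z$ is within total variation distance
$$\int(1-p-R_\Delta)_+\,d\gamma\le\gamma\{R_\Delta<1-p\}\le e^{-L^2/2}$$
of $R_\Delta\gamma=\mathcal N(\Delta,I)$. So, up to negligible error, the routine returns $a+\frac12\Lambda\sqrt t\,G$. Applying Lemma 4.2 at each of at most $B$ nodes shows that this is an exact answer up to a negligible error $e_*$. The bound is uniform in the offsets.

**Removing the oracle.** Answer oracle calls by the lazy routine itself, returning $0$ at recursion depth $n$. Every circuit then has at most $K+n^2K\le K^2$ gates. Let $e_j$ be the worst error with $j$ levels remaining. Since the oracle is used with probability $p$, and then at most $B$ times,
$$e_j\le e_*+pB\,e_{j-1}=e_*+e_{j-1}/8.$$
Thus $e_n$ is negligible.

**Cost.** Abort if there are more than $1+nB$ calls. This requires at least $n+1$ of the first $1+nB$ coins to select the accurate execution, which has probability at most $(eBp)^{n+1}=(e/8)^{n+1}$.

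Also abort if a standard Gaussian draw, or a draw of $Z$, has norm above $e^{2L}$. This has negligible probability, because the corrected density is at most $R_\Delta\gamma/p$.

What remains is $K^{O(J)}$ operations. Each is a call to Lemma 2.1 or a linear combination with coefficients of size $e^{O(L)}$. Hence every vector has norm at most $\exp(K^{O(J)})$, and each call to Lemma 2.1 costs $K^{O(J)}$ queries. ∎

## 5 High-accuracy sampling with $\kappa^{2/3}d^{o(1)}$ complexity

**Theorem 5.1.** *With $\kappa^{2/3}K^{O(J)}$ gradient queries on every run, one can sample from a law $\mu$ for which $\mathsf{KL}(\mu\|\pi)$ is negligible.*

Theorem 1.1 follows by the inequalities of Pinsker and Talagrand.

### 5.1 The chain

For a scale $t$ and a center $y$, translate $p_\rho$ by $-\rho\sqrt t\,g_t(y)$ to obtain
$$q_\rho^y(u)\propto\exp\big(-|u|^2/2-f_{t(1-\rho^2)}(y+\sqrt t\rho u)\big).$$
This is the law of $\rho Y+\sqrt{1-\rho^2}\,G$ for independent $Y\sim q_1^y$ and $G\sim\gamma$. In these coordinates the flow of $\mathsf D$ is
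$$\dot u=-\sqrt t\,G_\rho^y(u),\qquad G_\rho^y(u)=g_{t(1-\rho^2)}(y+\sqrt t\rho u).$$
Its flow map $\Phi^y_{\rho_0\to\rho_1}$ sends $q^y_{\rho_0}$ to $q^y_{\rho_1}$. Set
$$h=\kappa^{-1/3}(K\Lambda)^{-2},\qquad s=K\Lambda h,\qquad a=\sqrt{1-s^2},\qquad b=\frac1{2a}.$$
These choices give $\kappa s^4/h\le1$ and $s^{-2}=\kappa^{2/3}K^{O(J)}$.

**Lemma 5.2 (Randomized transport).** *Let $t\le h$, $-0.9\le\rho_0<\rho_1\le0.9$ and $\Phi=\Phi^y_{\rho_0\to\rho_1}$. There is a smooth random map $\widehat\Phi$ with the following properties. Write $\Delta=\widehat\Phi-\Phi$, and let $\bar\Delta$ be its average over the randomness of the map.*

1. *$\widehat\Phi(u)=u+\sqrt t\sum_ib_iv_i$ with $\sum_i|b_i|\le K$. The $v_i$ form an admissible circuit with at most $K$ gates, scales at most $t$ and offsets of norm at most $|y|+|u|$.*
2. *$\Delta$ and $\Phi-\mathrm{id}$ are $Kt$-Lipschitz, and $\|\Delta\|_{L^2(q^y_{\rho_0})}$ is negligible.*
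3. *For $t=h$ there is a negligible $\iota$, independent of $y$, such that whenever $\mathcal E=\mathsf{KL}(\mu\|q^y_{\rho_0})$,*
$$\mathbb E_\mu\big[|\Delta|^2+|\nabla\Delta|^2\big]\le K^2h^2(\mathcal E+\iota),\qquad\mathbb E_\mu|\bar\Delta|^2\le K^2h^4(\mathcal E+\iota).$$

The proof is in Appendix B.1. By property 1, we can apply Theorem 4.1 to each gate independently and pad. This samples $\mathcal N(\widehat\Phi(u),\sigma^2I)$ for any $\sigma\ge K\Lambda t$, with negligible error and $K^{O(J)}$ queries.

Take $t=h$. The chain is
$$u_{k+1}=a\,\widehat\Phi^{y_k}_{-1/2\to b}(u_k)+sG_k,\qquad y_{k+1}=y_k+\sqrt h\,u_{k+1},\tag{5.1}$$
with fresh randomness at each step. The choice of $s$ makes each step implementable.

The reference measures are
$$\Pi_\rho(y,u)=\pi_h(y)\,q_\rho^y(u)=\gamma(u)\,\pi_{h(1-\rho^2)}(y+\sqrt h\rho u).$$
The map $(y,u)\mapsto(y+\sqrt h\,u,u)$ is a bijection sending $\Pi_{1/2}$ to $\Pi_{-1/2}$. The update $u\mapsto au+sG$ sends $q^y_b$ to $q^y_{1/2}$. So with exact transport, (5.1) would preserve $\Pi_{-1/2}$.

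**Lemma 5.3 (One step).** *Fix $y$. Let $u\sim\mu$ with $\mathcal E=\mathsf{KL}(\mu\|q^y_{-1/2})$, and let $u'$ be its update in (5.1). Then*
$$\mathsf{KL}(\operatorname{law}u'\,\|\,q^y_{1/2})\le(1-s^2/8)\,\mathcal E+s^2\iota,\qquad\big|\mathbb E[u'-\Phi^y_{-1/2\to1/2}(u)]\big|^2\le Cs^4(\mathcal E+\iota).$$

The proof is in Appendix B.2. Define
$$E_k=\mathsf{KL}(\operatorname{law}(y_k,u_k)\,\|\,\Pi_{-1/2}),\qquad P_k=\mathsf{KL}(\operatorname{law}y_k\,\|\,\pi_h),\qquad\mathcal E_k=E_k-P_k.$$
The chain rule and Lemma 5.3 give
$$E_{k+1}\le E_k-\tfrac{s^2}8\,\mathcal E_k+s^2\iota.\tag{5.2}$$

### 5.2 Accelerated mixing via shifted divergences

Inequality (5.2) dissipates only the conditional part $\mathcal E_k$. To control $P_k$, we use the shifted divergences
$$S_j(k)=\inf\Big\{\mathsf{KL}(\operatorname{law}z\,\|\,\pi_h)+\frac{\mathbb E|y_k-z|^2}{jh}\Big\},$$
where the infimum is over random variables $z$ coupled with $y_k$.

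**Lemma 5.4 (Three-point inequality).** *For $j>40$ and $k\ge1$,*
$$\frac{S_{j-1}(k+1)+S_{j-1}(k-1)}2\le S_j(k)+C\Big(\frac1j+s^4\Big)(\mathcal E_k+\iota).$$

*Proof.* **Coupling.** Fix a competitor $z$ for $S_j(k)$. Write $y=y_k$ and $x=y-z$, and draw $W\sim\gamma$ independently.

Conditionally on $(y,z)$, let $u_-$ and $u_+$ have the laws of $u_k$ and $u_{k+1}$ given $y_k=y$. Couple them optimally with $\Phi^y_{0\to-1/2}(W)$ and $\Phi^y_{0\to1/2}(W)$, respectively. Then $y_\pm=y\pm\sqrt h\,u_\pm$ has the law of $y_{k\pm1}$. Put
$$u(\rho)=\Phi^y_{-1/2\to\rho}(u_-),\qquad w(\rho)=\Phi^z_{0\to\rho}(W),\qquad e=|u(0)-W|,\qquad r=u_+-u(\tfrac12).$$
The flow maps are $2$-Lipschitz. So Talagrand's inequality and Lemma 5.3 give
$$\mathbb E[e^2+|r|^2]\le C(\mathcal E_k+\iota),\qquad\mathbb E\big|\mathbb E[r\mid y,z]\big|^2\le Cs^4(\mathcal E_k+\iota).\tag{5.3}$$

**Cancellation of momentum.** Let $D_\rho=G^y_\rho(u(\rho))-G^z_\rho(w(\rho))$ and $Q=\int_{-1/2}^{1/2}|D_\rho|^2d\rho$. Then $|u(\rho)-w(\rho)|\le e+\sqrt{hQ}$.

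The gradient of a convex $1$-smooth function is cocoercive, so $\langle D_\rho,x+\sqrt h\rho(u(\rho)-w(\rho))\rangle\ge|D_\rho|^2$. Integrating,
$$\int_{-1/2}^{1/2}\langle D_\rho,x\rangle\,d\rho\ge Q-\tfrac12\sqrt{hQ}\,\big(e+\sqrt{hQ}\big)\ge\tfrac12Q-he^2.$$
Let $z_\pm=z\pm\sqrt h\,w(\pm\frac12)$ and $x_\pm=y_\pm-z_\pm$. We have
$$x_++x_--2x=-h\int_{-1/2}^{1/2}D_\rho\,d\rho+\sqrt h\,r,\qquad|x_\pm-x|^2\le3h(e^2+hQ+|r|^2).$$
Since $h$ is small, the terms in $Q$ have a nonpositive sum, and
$$\frac12\sum_\pm\big(|x_\pm|^2+|x_\pm-x|^2\big)\le|x|^2+\sqrt h\langle x,r\rangle+Ch(e^2+|r|^2).\tag{5.4}$$

**Shift.** Let $\eta=2/j\le1/20$ and
$$z_\pm'=z\pm\sqrt h\,\Phi^z_{0\to\pm1/2}\big(W\pm\eta x/\sqrt h\big).$$
The map $(z,W)\mapsto z\pm\sqrt h\,\Phi^z_{0\to\pm1/2}(W)$ sends $\pi_h\otimes\gamma$ to $\pi_h$. By (2.2) and data processing,
$$\mathsf{KL}(\operatorname{law}z'_\pm\,\|\,\pi_h)\le\mathsf{KL}(\operatorname{law}z\,\|\,\pi_h)+\eta\,\frac{\mathbb E|x|^2}{jh}.\tag{5.5}$$
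The map $\Phi^z_{0\to\pm1/2}-\mathrm{id}$ is $h$-Lipschitz. So $z'_\pm=z_\pm+\eta x'_\pm$ with $|x'_\pm-x|\le h|x|$. Expanding the square,
$$|y_\pm-z'_\pm|^2\le|x_\pm|^2+|x_\pm-x|^2-2\eta\langle x,x'_\pm\rangle+2\eta^2|x'_\pm|^2\le|x_\pm|^2+|x_\pm-x|^2-\tfrac74\eta|x|^2.$$
Also $\sqrt h\,\mathbb E\langle x,r\rangle\le\frac\eta4\mathbb E|x|^2+\frac h\eta\mathbb E|\mathbb E[r\mid y,z]|^2$. Together with (5.3) and (5.4), this yields
$$\frac12\sum_\pm\mathbb E|y_\pm-z'_\pm|^2\le\big(1-\tfrac32\eta\big)\mathbb E|x|^2+Ch(1+js^4)(\mathcal E_k+\iota).$$
Divide by $(j-1)h=jh(1-\eta/2)$ and use $1-\frac32\eta\le(1-\eta)(1-\eta/2)$. Adding (5.5) and taking the infimum over $z$ completes the proof. ∎

**Proposition 5.5 (Entropy decay).** *For some $N=O(L/s^2)$, we have $E_N\le E_0/2+e^{O(L)}\iota$.*

*Proof.* We first bound the shifted divergences at the two ends of the range of $j$. Taking $z\sim\pi_h$ and using Talagrand's inequality gives
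$$S_j(k)\le4\kappa E_k/(jh).\tag{5.6}$$

For the other end, let $Q_y$ be the law of $y+\sqrt h\,u$ with $u\sim q^y_{1/2}$. This kernel preserves $\pi_h$, and
$$Q_y(x)\propto\exp\big(-|x-y|^2/(2h)-f_{3h/4}((x+y)/2)\big).$$
Thus $Q_y$ is $(1/h)$-strongly log-concave, and $\log(Q_y/Q_z)$ is $\ell$-Lipschitz with $\ell=2|y-z|/h$. The log-Sobolev and Talagrand inequalities give, for any $\nu$,
$$\mathsf{KL}(\nu\|Q_z)\le\mathsf{KL}(\nu\|Q_y)+\tfrac h2\ell^2+\ell\sqrt{2h\,\mathsf{KL}(\nu\|Q_y)}\le2\,\mathsf{KL}(\nu\|Q_y)+4|y-z|^2/h.$$
Compare the law of $(z,y_{k+1})$ with $\pi_h(dz)\,Q_z$, where $z$ and $y_{k+1}$ are independent given $y_k$. The chain rule, convexity and Lemma 5.3 give
$$P_{k+1}\le160\,S_{40}(k)+2(\mathcal E_k+\iota).\tag{5.7}$$

Now let $j_1=\lceil C_2\kappa/h\rceil$ and $N=\lceil C_3L/s^2\rceil$. Since $\kappa s^4/h\le1$, a large $C_3$ ensures $N^2\ge10j_1$. Put $\vartheta=\arccos(-1)/N$, and let $\langle\cdot\rangle$ denote the average over $1\le k<N$ with weights proportional to $\sin(k\vartheta)$. These weights are at most $C/N$.

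Average Lemma 5.4. Since $S\ge0$ and $\sin((k+1)\vartheta)+\sin((k-1)\vartheta)=2\cos\vartheta\sin(k\vartheta)$,
$$\cos\vartheta\,\langle S_{j-1}\rangle\le\langle S_j\rangle+C(1/j+s^4)\,\langle\mathcal E_k+\iota\rangle.$$
We have $(\cos\vartheta)^{j_1}\ge1/2$, so iteration gives
$$\langle S_{40}\rangle\le2\langle S_{j_1}\rangle+C(\log j_1+j_1s^4)\,\langle\mathcal E_k+\iota\rangle.$$

By (5.2), $E_k$ increases by at most $\iota$ per step, and $\sum_{k\le N}\mathcal E_k\le8E_0/s^2+8(N+1)\iota$. In particular $E_N\le\langle P_{k+1}+\mathcal E_{k+1}\rangle+N\iota$. Combining these bounds with (5.6) and (5.7),
$$E_N\le C\Big(\frac1{C_2}+\frac{\log j_1+j_1s^4}{Ns^2}\Big)E_0+e^{O(L)}\iota.$$
Choose $C_2$ large, and then $C_3$ large. ∎

### 5.3 Proof of Theorem 5.1

**Mixing.** Draw $x\sim\gamma_{1+3h/4}$ and $u_0\sim\gamma$ independently, and set $y_0=x+\sqrt h\,u_0/2$. Then $E_0\le\mathsf{KL}(\gamma\|\pi)\le\frac d2\log\kappa$. Apply Proposition 5.5 $n$ times. After $nN=\kappa^{2/3}K^{O(J)}$ steps, the law of $y_k$ is negligibly far from $\pi_h$.

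**Removing the smoothing.** Suppose $y\sim\pi_t$, and let $W,G\sim\gamma$ be independent. With $\rho_*=\sqrt3/2$, the point $y+\sqrt t\rho_*\Phi^y_{0\to\rho_*}(W)$ has law $\pi_{t/4}$. Adding $\sqrt t\,G/2$ gives law $\pi_{t/2}$.

By Lemma 5.2(2), replacing $\Phi$ by $\widehat\Phi$ changes this noisy transition negligibly in total variation. The modified transition can be implemented because $K\Lambda t\le1/2$. Repeat it $n$ times, starting at $t=h$. Smoothness of $f$ and convexity of KL give $\mathsf{KL}(\pi_t\|\pi)\le td/2$. So the result $\hat y$ is negligibly far from $\pi$ in total variation.

There are $e^{O(L)}$ transitions in these two stages, so the implementation errors have negligible sum. Abort if a state has norm above $e^{L^2}$, so that Theorem 4.1 always applies. The ideal states have second moments $e^{O(L)}$, by (5.2) and Talagrand's inequality, so aborting has negligible probability. On any abort, set $\hat y=0$.

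**From total variation to KL.** Replace $\hat y$ by $0$ if $|\hat y|>e^{2L}$. Then add Gaussian noise of variance $t_0=e^{-L^2}$, and let $\mu$ be the resulting law. By Gaussian concentration of $\pi$, the distance $\mathsf{TV}(\mu,\pi)$ is still negligible. Moreover,
$$\log\frac{\mu(x)}{\pi(x)}\le\ell(x):=\frac d2\log\frac\kappa{t_0}+\frac{|x|^2}2.$$
Using $\pi\log(\mu/\pi)\le\mu-\pi$ and Cauchy–Schwarz,
$$\mathsf{KL}(\mu\|\pi)\le\int(\mu-\pi)_+(1+\ell)\le\sqrt{\mathsf{TV}(\mu,\pi)}\;\|1+\ell\|_{L^2(\mu)}.$$
The last factor is $e^{O(L)}$, so the right side is negligible. ∎

### 5.4 Extension to non-log-concave targets

As in [AC24, §5.2], we assume here an oracle for the proximal map of $f$ with step $1/(2\beta)$.

**Corollary 5.6.** *Suppose $\|\nabla^2f\|_{\rm op}\le\beta$ and $\pi$ satisfies a log-Sobolev inequality with constant $1/\alpha$. Given a sample from $\mu_0$ with $\mathsf{KL}(\mu_0\|\pi)\le E$, total variation error $\varepsilon$ is achievable with $\kappa d^\delta\log^{O_\delta(1)}(\kappa d(3+E)/\varepsilon)$ queries, for every $\delta>0$.*

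*Proof.* The proximal sampler [LST21] with step $1/(2\beta)$ contracts KL by the factor $(1+1/(2\kappa))^{-2}$ per iteration [CCSW22, Theorem 3]. So $N=O(\kappa\log((3+E)/\varepsilon))$ iterations reach error $\varepsilon/2$. Each iteration samples a distribution with condition number at most $3$, whose mode is supplied by the oracle. Apply Theorem 1.1 with accuracy $\varepsilon/(2N)$. ∎

## 6 Discussion

- **Can $\kappa^{2/3}$ be lowered to $\sqrt\kappa$?** Gaussian targets require $\widetilde\Omega(\min\{\sqrt\kappa,d\})$ queries [CDL+24]. Our loss comes from the constraint $s\gtrsim h$, which is needed both to absorb the score noise and to dominate the entropy error.
- **What is the exact dimension dependence?** The exponent of $\log d$ now lies between $1/3$ and $1/2$.
- **Does the theorem extend to Rényi divergences?** This would require control of the algorithm on events far rarer than those we discard.

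## Appendix A. Deferred details for §3

### A.1 Proof of Lemma 3.2

**Cumulants.** The *split norm* of a tensor is its largest operator norm over all partitions of its indices into two nonempty groups. Let $Y$ have Poincaré constant $1$ and log-Laplace transform $\Psi$. We claim that its $j$th cumulant has split norm at most $(j-1)!$.

Expand $e^{\langle\xi,Y\rangle-\Psi(\xi)}=\sum_a\langle\xi^{\otimes a},A_a(Y)\rangle$, with $A_a$ symmetric. Then $A_0=1$ and $\mathbb EA_a=0$ for $a\ge1$. For symmetric $S$ we have $\partial_i\langle S,A_a\rangle=\langle S_i,A_{a-1}\rangle$, where $S_i$ is the $i$th slice of $S$. Iterating the Poincaré inequality gives $\mathbb E\langle S,A_a\rangle^2\le|S|^2$. Hence $\Gamma_{ab}=\mathbb E[A_a\otimes A_b]$ has operator norm at most $1$. Now
$$\Psi(\xi+\xi')-\Psi(\xi)-\Psi(\xi')=\log\Big(1+\sum_{a,b\ge1}\langle\xi^{\otimes a},\Gamma_{ab}\,\xi'^{\otimes b}\rangle\Big).$$
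Compare the terms of bidegree $(a,b)$. Operator norms multiply under tensor products, and do not increase when each side is symmetrized. So the cumulant of order $a+b$, divided by $a!\,b!$, has operator norm at most the coefficient of $x^ay^b$ in
$$-\log\Big(1-\frac{xy}{(1-x)(1-y)}\Big)=\log\frac{(1-x)(1-y)}{1-x-y}.$$
That coefficient is $(a+b-1)!/(a!\,b!)$, which proves the claim.

Let $Y$ have density proportional to $e^{-tF-|\cdot-x|^2/2r}$. Differentiating $\nabla F_r(x)=\mathbb E\nabla F(Y)$ shows that $\nabla^jF_r(x)$ is $r^{1-j}$ times a block of the $j$th cumulant of $(Y,\nabla F(Y))$. This vector has Poincaré constant at most $2r$. Since $r=1-\rho^2\ge0.19$,
$$\widehat T_j:=T_j/(j-1)!\quad\text{has split norm at most }C^j\text{ for }j\ge2.\tag{A.1}$$

**Commutation rules.** For $\psi(r,x)$ evaluated at $(1-\rho^2,\rho u)$, the chain rule gives
$$\mathsf D\psi=\delta(\nabla_x\psi)-2\rho\big(\partial_r-\tfrac12\Delta_x+t\nabla F_r\cdot\nabla_x\big)\psi.$$
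Differentiating the equation for $F_r$ therefore yields, for $j\ge1$,
$$\mathsf DT_j=\delta T_{j+1}+t\rho\sum_{\varnothing\ne I\subsetneq[j]}T_{|I|+1}*T_{j-|I|+1}.\tag{A.2}$$
Here $*$ contracts one index of each factor, and $I$ lists the free indices of the first factor.

From now on, indices range over the $2d$ coordinates of $(u,z)$, the tensors $T_j$ are extended by zero, and $\delta$ is the adjoint of $\nabla$ in $L^2(p_\rho\otimes\gamma)$. We have
$$\nabla\widehat T_j=j\rho\,\widehat T_{j+1},\qquad\nabla\delta v=\delta\nabla v+(I+t\rho^2H)v,\qquad\mathsf D\delta v=\delta\mathsf Dv+t\rho\,\delta(Hv).\tag{A.3}$$
The last rule is the adjoint of $\mathsf D\nabla-\nabla\mathsf D=t\rho H\nabla$.

**Words.** A *word* is a tensor field built from a constant unit vector by the moves below. Its *length* is the total cost of the moves.

- Permute indices, or apply a constant matrix of norm at most $1$ to one index (cost $0$).
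- Multiply by $\rho$, or apply $\delta$ to one index (cost $1$).
- Contract with $\widehat T_j$, $j\ge2$, along at least one but not all indices of $\widehat T_j$ (cost $j$). We call the contracted indices *inputs* and the others *outputs*.

Consider a word of length $\ell\ge1$. By (A.3), its gradient is a combination of words of length at most $\ell+C$, with total absolute coefficient at most $2\ell$ and no additional $\delta$'s. By (3.3), $\mathsf A$ and $\mathsf B$ produce words of length at most $\ell+C$ with total coefficient at most $C\ell$.

The same holds for $\mathsf D$, with total coefficient at most $C\ell^2$. Only the two terms of (A.2) need checking. For the first, use
$$(\delta T_{j+1})\cdot v=\delta(T_{j+1}\cdot v)+T_{j+1}\cdot\nabla v.$$
For the second, each factor carries at least one index of $T_j$, and $T_j$ has both an input and an output. So one factor carries an input while the other carries an output. Apply them in that order, with the linking index as an output of the first and an input of the second. After normalization, these terms have total coefficient at most $\sum_I|I|!\,(j-|I|)!/(j-1)!\le j^2$.

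**Norms.** By (A.1), a word of length $\ell$ without $\delta$'s is bounded pointwise by $C^\ell$. Integration by parts and (A.3) give
$$\|\delta v\|_{L^2}^2\le\|\nabla v\|_{L^2}^2+2\|v\|_{L^2}^2.$$
For a general word, bound the moves after the last $\delta$ using (A.1), apply this inequality, and expand $\nabla v$. This removes one $\delta$. After at most $\ell$ rounds, during which all lengths remain $O(\ell)$, we obtain the $L^2$ bound $(\ell+1)^{C\ell}$.

Each coordinate of $z$, $\nabla U$, $Hz$, $\delta H$ and $\mathsf BM$ is a word of bounded length. Applying $\mathsf V$ a total of $k$ times and summing over coordinates proves the lemma for these functions. By (3.4), it also proves it for $M$ when $k\ge1$. Finally, $\frac d{d\rho}\mathbb EM=\mathbb E\,\delta H=0$, so $\mathbb EM=0$. The Poincaré inequality then gives $\|M\|_{L^2}\le\sqrt d$. ∎

### A.2 Proof of Lemma 3.3

Measure states by $\max\{\|u\|_{L^2},\|z\|_{L^2}\}$. In a program of spread at most $1/2$, induction shows that each $o_i$ is $2$-Lipschitz in the input. So the programs $\hat v_j$ for the field at the nodes are $2\mathfrak m$-Lipschitz.

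On a piece of length $\ell$, let $w_{ij}$ be the integral of the $j$th Lagrange polynomial up to the $i$th node or the endpoint. Then $\sum_j|w_{ij}|\le n\ell$. Given the computed initial state $\hat x$, start from $x_i=\hat x$ and repeat $n$ times the simultaneous update
$$x_i\leftarrow\hat x+\sum_jw_{ij}\,\hat v_j(x_j).$$
Use the same formula once more for the endpoint.

The true states satisfy these equations up to negligible error, by Lemma 3.2 and because they have the laws $p_\rho\otimes\gamma$. The update contracts by the factor $2\mathfrak mn\ell\le1/2$. If $\hat x$ has error $e$, the initial node errors are at most $e+C\sqrt d$. Up to negligible terms, the final node errors are then at most $2e$, and the endpoint error is at most $(1+4\mathfrak mn\ell)e$. Over all pieces, errors are amplified by at most $\exp(4\mathfrak mnT)\le2$.

Substituting $(u,z)$ plus forms of mass at most $0.01$ into a program multiplies its output mass by at most $1.01$. The resulting spread is at most $1.01\sigma+0.01$. By induction, each computed state differs from $(u,z)$ by forms of mass at most $1.01\,n\mathfrak mT\le0.01$. ∎

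## Appendix B. Deferred details for §5

### B.1 Proof of Lemma 5.2

Work in the coordinates of §3; the translations do not affect the estimates. Let $T=\rho_1-\rho_0$, and let $u_\rho$ be the exact flow of $\mathsf D$ from $u$ at $\rho_0$.

Lemma 3.3 applies with $\mathfrak m=t/\varpi$. Each computed state is $u$ plus a combination of values of $M$ of total weight $O(nt)$. Let $\widehat M_\rho$ interpolate the values of $M$ at the computed nodes. With $\tau$ uniform on $[\rho_0,\rho_1]$, define
$$\hat u_\rho=u-t\int_{\rho_0}^\rho\widehat M_{\rho'}\,d\rho',\qquad\widehat\Phi(u)=\hat u_{\rho_1}-tT\big(M_\tau(\hat u_\tau)-\widehat M_\tau\big).$$

*Property 1.* Undo the translations and use (3.2). The offsets become $y+\sqrt t\rho_iu$, and the scales lie in $[t/9,t]$. We get $\sum_j|A_{ij}|=O(nt)\le\omega/3$ and $\sum_i|b_i|=O(n)$.

*Property 2.* Under $p_{\rho_0}$, the errors $\widehat M_\rho-M_\rho(u_\rho)$ and $\hat u_\rho-u_\rho$ are negligible in $L^2$, uniformly in $\rho$. Hence so is $\Delta$.

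Call a map *$c$-tame* if both it and its Jacobian are $c$-Lipschitz, the latter in Hilbert–Schmidt norm. By (A.1) with $j=3$ and the chain rule, $M_\rho\circ(\mathrm{id}+\psi)$ is $C$-tame whenever $\psi$ is $1$-tame. Since $nt$ is small, induction shows that every value of $M$ in the program is a $C$-tame function of $u$. The same holds for $M_\rho(u_\rho)$, by passing to the limit in the exact Picard iteration. Hence $\Delta$, $\hat u_\rho-u_\rho$ and $\Phi-\mathrm{id}$ are $Cnt$-tame.

*Property 3.* Under $p_{\rho_0}$, tameness gives
$$\mathbb E|\nabla\Delta|^2=\mathbb E\langle\Delta,\delta\nabla\Delta\rangle\le Cd\,\|\Delta\|_{L^2},$$
which is negligible. Thus $|\Delta|$, $|\nabla\Delta|$ and $|\hat u_\rho-u_\rho|$ are $Cnh$-Lipschitz functions that are negligible in $L^2(p_{\rho_0})$.

Since $W_2^2(\mu,p_{\rho_0})\le2\mathcal E$ and $1/h=e^{O(L)}$, their squared $L^2(\mu)$ norms are at most $Cn^2h^2(\mathcal E+\iota)$. Finally, averaging over $\tau$ cancels $\widehat M$:
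$$\bar\Delta=-h\int_{\rho_0}^{\rho_1}\big(M_\rho(\hat u_\rho)-M_\rho(u_\rho)\big)\,d\rho.$$
As $M_\rho$ is $1$-Lipschitz, this gives the last bound. ∎

### B.2 Proof of Lemma 5.3

Write $\Phi=\Phi^y_{-1/2\to b}$, $q=q^y_b\propto e^{-U}$ and $\xi=\Delta-\bar\Delta$. By Lemma 5.2(2), $\Phi+\xi$ is a diffeomorphism. Also $\mathsf{KL}(\Phi_\#\mu\|q)=\mathcal E$. The change of variables formula gives
$$\mathsf{KL}((\Phi+\xi)_\#\mu\,\|\,q)-\mathcal E=\mathbb E_\mu\big[U(\Phi+\xi)-U(\Phi)-\log\det(I+(\nabla\Phi)^{-1}\nabla\xi)\big].$$
Use $\nabla^2U\preceq2I$, and $-\log\det(I+A)\le-\operatorname{tr}A+|A|^2$ for $\|A\|_{\rm op}\le1/2$. The linear terms vanish on averaging over $\tau$. By convexity of KL and Lemma 5.2(3), the variable $Y=(\Phi+\xi)(u)$ satisfies
$$\mathsf{KL}(\operatorname{law}Y\,\|\,q)\le\mathcal E+CK^2h^2(\mathcal E+\iota).$$

Now $u'/a=Y+\bar\Delta(u)+(s/a)G$. Split the noise into two independent parts of variance $v=s^2/(2a^2)$. Use the first to absorb $\bar\Delta$ through (2.2), at cost $\mathbb E|\bar\Delta|^2/(2v)$. By (2.1), the second contracts KL by the factor $(1+v)/(1+2v)\le1-s^2/4$. Therefore
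$$\mathsf{KL}(\operatorname{law}u'\,\|\,q^y_{1/2})\le\Big(1-\frac{s^2}4\Big)\Big[\mathcal E+CK^2\Big(h^2+\frac{h^4}{s^2}\Big)(\mathcal E+\iota)\Big].$$
Since $s=K\Lambda h$ and $\Lambda$ is large, the first claim follows.

For the second claim, the mean in question is $a\,\mathbb E_\mu\bar\Delta+\mathbb E_\mu\psi$, where
$$\psi=(a\,\Phi^y_{1/2\to b}-\mathrm{id})\circ\Phi^y_{-1/2\to1/2}.$$
The map $\psi$ has mean zero under $q^y_{-1/2}$. It is $Cs^2$-Lipschitz, because $1-a$ and $b-\frac12$ are at most $s^2$. Talagrand's inequality gives $|\mathbb E_\mu\psi|^2\le Cs^4\mathcal E$. Lemma 5.2(3) and $K^2h^4\le s^4$ bound the other term. ∎
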